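\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\src}{\operatorname{src}}
\newcommand{\tgt}{\operatorname{tgt}}
\newcommand{\Hub}{\operatorname{Hub}}
\newcommand{\Ot}{\tilde O}
\newcommand{\Diam}{\textsc{Diameter}}
\newcommand{\ANC}{\textsc{All-Nodes $k$-Cycle}}

\title{Approximate Diameter stays hard on subcubic graphs,\\
and is hard at time $n^{6/5}$ up to ratio 2 on sparse digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under the $k$-Orthogonal Vectors hypothesis, a $(2-\frac1k-\varepsilon)$-approximation of undirected unweighted \Diam{} needs time $n^{k/(k-1)-o(1)}$, even on graphs of maximum degree~3 and even with additive error $n^{o(1)}$. This strengthens theorems of Bonnet ($k=4$) and of Dalirrooyfard, Li and Vassilevska Williams.

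On sparse directed unweighted graphs we go past this trade-off. Under the All-Nodes Cycle hypothesis, \emph{every} ratio below~2 needs time $n^{6/5-o(1)}$, which conditionally refutes Bonnet's conjecture on the approximability of \Diam. The exponent $6/5$ cannot be raised above $4/3$: we give a combinatorial $(2-\frac1{2k})$-approximation for directed weighted graphs in time $\Ot(m^{1+k/(3k-1)})$. Finally, we reach a ratio below $7/4$ on undirected graphs in time $O(m^{1.46})$.
\end{abstract}

\section{Introduction}\label{sec:intro}

\Diam{} is the problem of computing $\diam(G)$, the largest distance from one vertex to another in a graph or digraph~$G$. We write $n$ and $m$ for the numbers of vertices and edges, and call $G$ \emph{sparse} if $m=\Ot(n)$. An algorithm has \emph{ratio} $\alpha$ and \emph{additive error} $\beta$ if its output lies between $\diam(G)/\alpha-\beta$ and $\diam(G)$. The additive error is~0 unless we mention it.

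Ratio 2 is achievable in time $\Ot(m)$, and ratio $3/2$ in time $\Ot(m^{3/2})$~\cite{RV13,Chechik14}. For undirected graphs, Cairo, Grossi and Rizzi~\cite{CGR16} obtain ratio $2-2^{-k}$ in time $\Ot(mn^{1/(k+1)})$, with an additive error below the largest edge weight. Their scheme was recently derandomized~\cite{KRQV26}. For directed graphs, Abboud, Dalirrooyfard, Li and Vassilevska Williams~\cite{ADLV23} use fast matrix multiplication to obtain ratio $7/4$ (or $7/4+\varepsilon$ with weights) in time $O(m^{1.458})$. They also give faster algorithms with larger ratios, whose exponents all exceed $7/5$ even if the matrix multiplication exponent $\omega$ is~2.

\paragraph*{Two hypotheses}

Lower bounds for \Diam{} were traditionally stated under the Strong Exponential Time Hypothesis (SETH), whose refutation was announced in October 2026~\cite{ETH26}. Their proofs only use the \emph{$k$-Orthogonal Vectors ($k$-OV) hypothesis}. This is a consequence of SETH~\cite{Williams05} which remains open; see~\cite{Chukhin26} for its status. Our first theorem rests on it.

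Our second theorem rests on the \emph{All-Nodes Cycle hypothesis}, introduced in~\cite{ADLV23} to study the roundtrip diameter. It says that, for large $k$, checking whether all the vertices in one part of a sparse $k$-partite digraph lie on $k$-cycles takes essentially quadratic time. Section~\ref{sec:prelim} states both hypotheses precisely.

\paragraph*{Lower bounds for \Diam}

Ratio $3/2-\varepsilon$ needs time $n^{2-o(1)}$~\cite{RV13}, and ratio $5/3-\varepsilon$ needs time $n^{3/2-o(1)}$~\cite{Backurs18,Li21}. Bonnet showed that ratio $7/4-\varepsilon$ needs time $n^{4/3-o(1)}$, first on directed weighted graphs~\cite{Bonnet20} and then on undirected unweighted ones~\cite{Bonnet21}. These are the first steps of a staircase: ratio $2-\frac1k-\varepsilon$ needs time $n^{k/(k-1)-o(1)}$. The whole staircase is due to Li~\cite{Li21} and to Dalirrooyfard and Wein~\cite{DW21} for digraphs, and to Dalirrooyfard, Li and Vassilevska Williams~\cite{DLV21} for undirected graphs.

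The undirected constructions of~\cite{Bonnet21,DLV21} separate diameter $k$ from diameter $2k-1$, and have vertices of polynomial degree. A constant additive error therefore escapes them. This matters because the algorithms of~\cite{CGR16} do have an additive error. The usual remedy is to subdivide the edges, but the midpoints of two edges may then be as far apart as $k+1$ original edges. The gap drops to $(2k-1)/(k+1)$. For ratio $7/4-\varepsilon$ one has to take $k=11$, and only gets the exponent $11/10$. We recover the exponent $4/3$, and likewise every other step.

\begin{theorem}\label{thm:undir}
Let $k\geqslant2$ be an integer, $\varepsilon>0$, and $0<\delta<\frac1{k-1}$. Under the $k$-OV hypothesis, no algorithm running in time $O(n^{k/(k-1)-\delta})$ approximates \Diam{} with ratio $2-\frac1k-\varepsilon$ and additive error $n^{\delta/4}$ on undirected unweighted graphs of maximum degree~$3$.
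\end{theorem}

Theorem~\ref{thm:undir} implies the main theorems of~\cite{Bonnet21} and~\cite{DLV21}, and its proof is much shorter than that of the latter.

The main question is whether the staircase is the truth. Bonnet~\cite[Conjecture~2]{Bonnet21} conjectured that it is: for every $k$, sparse \Diam, directed or not and weighted or not, should admit ratio $2-\frac1k$ in time $\Ot(n^{1+1/k})$. We show that this fails on digraphs for every $k\geqslant6$, under the All-Nodes Cycle hypothesis.

\begin{theorem}\label{thm:dir}
Let $\varepsilon>0$ and $c\geqslant1$. Suppose that sparse directed unweighted \Diam{} can be approximated with ratio $2-\varepsilon$ and constant additive error in time $O(n^c)$. Then, for every $k$, \ANC{} can be solved in time $O(N^{5c/3})$ on instances of size~$N$. In particular $c\geqslant6/5$ under the All-Nodes Cycle hypothesis.
\end{theorem}

The exponent does not depend on $\varepsilon$. In view of~\cite{CGR16}, directed \Diam{} is thus conditionally harder than undirected \Diam, which answers a question of~\cite{ADLV23}. To contradict Bonnet's conjecture, it is enough that \ANC{} needs time $N^{5/3+\Omega(1)}$ for a single value of~$k$.

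\paragraph*{Limits on further lower bounds}

Li~\cite{Li21} gave nondeterministic algorithms that essentially match the staircase on unweighted graphs. A reduction that passes the staircase should hence start from a problem with short certificates for both answers. \ANC{} is such a problem: one guesses all the cycles, or one guesses a vertex lying on none.

Our last two theorems are unconditional. The first limits how far Theorem~\ref{thm:dir} can be improved.

\begin{theorem}\label{thm:algdir}
For every integer $k\geqslant2$, directed weighted \Diam{} has a randomized $(2-\frac1{2k})$-approximation running in time $\Ot(m^{1+k/(3k-1)})$.
\end{theorem}

The case $k=2$ gives ratio $7/4$ in time $\Ot(m^{7/5})$, which improves on the whole scheme of~\cite{ADLV23}. No matrix multiplication is used; beating $m^{3/2}$ combinatorially was left open in~\cite{ADLV23}. The exponent tends to $4/3$ as $k$ grows.

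The second concerns undirected graphs at ratio $7/4-\varepsilon$. To our knowledge, no exponent below $3/2$ was known there for sparse graphs.

\begin{theorem}\label{thm:algundir}
For every integer $\kappa\geqslant1$, undirected weighted \Diam{} has a randomized $(\frac74-\frac1{64\kappa})$-approximation running in time $m^{1+\gamma+o(1)}$, where $\gamma=\frac{\omega+1+2/\kappa}{\omega+5}$.
\end{theorem}

With $\omega<2.372$~\cite{ADVXXZ25} and $\kappa=200$, the time is $O(m^{1.46})$. In particular, the 4 vs 7 problem of~\cite{Bonnet21} can be solved in that time.

Two gaps remain. On sparse digraphs, we only place the optimal exponent for ratios tending to~2 between $6/5$ and $4/3$. On undirected graphs, Theorem~\ref{thm:undir} extends the staircase to more algorithms and to a smaller class of inputs, but does not move its corners. We do not settle the algorithmic half of Bonnet's conjecture in that case.

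\paragraph*{Techniques}

For Theorem~\ref{thm:undir}, we obtain the gap $2-\frac1k$ at an arbitrarily large constant diameter, so that subdividing costs almost nothing. As in~\cite{DLV21}, which builds on~\cite{Backurs18,Bonnet21}, a vertex holds several stacks of vectors, and arrays of indices tie the stacks together. The difficulty is that every vertex must be able to get rid of its arrays, while a cheating path must not be able to switch them. Our new ingredient is a \emph{clock} on each array. An array that escorts a path from one stack to another has to run through its entire clock. All clocks tick in parallel, so an honest path discards its old arrays while it uses new ones.

For Theorem~\ref{thm:dir}, we write each vertex to be checked as a triple $(x_1,x_2,x_3)$. A path that checks it runs through a copy of the input digraph which remembers only two of the three coordinates. The third is known at both ends of the path. This is where $N^{5/3}$ replaces $N^2$. The other pairs of vertices are served by back arcs, as in~\cite{Bonnet20,DW21,Li21}.

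Theorem~\ref{thm:algdir} selects two sets of vertices as in Li's nondeterministic algorithm~\cite{Li21}, and compares them by meeting in the middle as in~\cite{ADLV23}. We add a step that removes most of the overlap between the balls, after which plain enumeration is fast enough. Bounded overlap plays a similar role in~\cite{TZ01,Backurs18,KRQV26}. Theorem~\ref{thm:algundir} lets the balls stop short of each other. It bridges the gap with the labels of Thorup and Zwick~\cite{TZ05}, and ends with the sparse matrix product used in~\cite{ADLV23}.

\paragraph*{Organization}

Section~\ref{sec:prelim} fixes notation and states the hypotheses. Section~\ref{sec:clocks} gives an undirected reduction with constant diameter, and Section~\ref{sec:degree} derives Theorem~\ref{thm:undir} from it. Section~\ref{sec:directed} proves Theorem~\ref{thm:dir}. Section~\ref{sec:algo} proves Theorems~\ref{thm:algdir} and~\ref{thm:algundir}.

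\section{Preliminaries}\label{sec:prelim}

We write $[\ell]=\{1,\dots,\ell\}$, and $d(u,v)$ for the distance from $u$ to $v$. If an argument of $d$ is a set, we take the minimum over that set. Weights are non-negative integers bounded by a polynomial in~$n$. The notation $\Ot$ hides polylogarithmic factors. Both hypotheses below concern randomized algorithms, and our reductions are deterministic.

The \emph{$k$-OV} problem takes a set $S$ of $N$ vectors of $\{0,1\}^\ell$. It asks for an \emph{orthogonal $k$-tuple}, that is, $w_1,\dots,w_k\in S$, not necessarily distinct, with no index $i$ such that $w_1[i]=\dots=w_k[i]=1$. The \emph{$k$-OV hypothesis} says that there is no $\delta>0$ for which $k$-OV can be solved in time $N^{k-\delta}\ell^{O(1)}$.

The \ANC{} problem takes a digraph with parts $V_1,\dots,V_k$, all of whose arcs go from some $V_i$ to $V_{i+1}$, indices being taken modulo~$k$. It asks whether every vertex of $V_1$ lies on a cycle of length~$k$. The size $N$ of an instance is its number of vertices and arcs. The \emph{All-Nodes Cycle hypothesis}~\cite{ADLV23} says that there is no $\delta>0$ for which the problem can be solved in time $O(N^{2-\delta})$ for every fixed $k\geqslant3$.

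\section{An undirected reduction with clocks}\label{sec:clocks}

Fix integers $k\geqslant2$ and $U\geqslant3$, and set $K=kU-2$. In this section, hidden constants depend on $k$ and~$U$.

\begin{proposition}\label{prop:clocks}
From a set $S$ of $N$ vectors of $\{0,1\}^\ell$, one can build in time $\Ot(N^{k-1})\,\ell^{O(1)}$ an undirected unweighted graph $G$ with $N^{k-1}\ell^{O(1)}$ vertices and edges, such that $\diam(G)\leqslant K$ if $S$ has no orthogonal $k$-tuple, and $\diam(G)\geqslant2K-U-2$ otherwise.
\end{proposition}

\subsection{Construction}

A \emph{stack} is a sequence $(s_1,\dots,s_r)$ of vectors of $S$ with $0\leqslant r\leqslant k-1$. An \emph{array} is a tuple $c=(c_1,\dots,c_{k-1})\in[\ell]^{k-1}$. The stack \emph{left-fits} $c$ if $s_a[c_i]=1$ whenever $a\leqslant i$. It \emph{right-fits} $c$ if $s_a[c_i]=1$ whenever $a\leqslant k-i$. Both properties pass to prefixes of the stack.

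\paragraph*{Vertex set}

We use three disjoint infinite sets of names: red stack names, blue stack names, and guard names. A \emph{configuration} consists of the following data.
\begin{itemize}
\item Every stack name $p$ has an integer \emph{height} $h(p)\geqslant0$ and a stack of exactly $\lfloor h(p)/U\rfloor$ vectors.
\item There are finitely many \emph{guards}, with distinct guard names. A guard has a \emph{left end} and a \emph{right end}, which are two distinct stack names. It also has an array and a \emph{clock} $\theta\in[K-1]$. Its \emph{life} is $\min(\theta,K-\theta)$.
\end{itemize}
These data must satisfy four conditions.
\begin{enumerate}
\item[(V1)] $\sum_p h(p)\leqslant K$.
\item[(V2)] If a guard has left end $p$, right end $q$, array $c$ and clock $\theta$, then $h(p)\leqslant K-\theta$ and $h(q)\leqslant\theta$. Moreover the stack of $p$ left-fits $c$, and the stack of $q$ right-fits~$c$.
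\item[(V3)] Any two distinct names of positive height are the two ends of some guard.
\item[(V4)] The sum of $3^{\text{life}}$ over all the guards is at most $B=K^2\,3^K$.
\end{enumerate}
Note that an end of a guard may have height~0. A \emph{renaming} permutes each of the three sets of names. The vertices of $G$ are the configurations up to renaming.

\paragraph*{Edge set}

Two configurations, with height functions $h$ and $h'$, are \emph{consecutive} if the following holds.
\begin{enumerate}
\item[(E1)] For every $p$, we have $|h(p)-h'(p)|\leqslant1$, and one of the two stacks of $p$ is a prefix of the other. Moreover $\sum_p\max(h(p),h'(p))\leqslant K+1$.
\item[(E2)] A guard name present in both configurations has the same left end, right end and array in both, and its two clocks differ by at most~1.
\item[(E3)] A guard present in only one configuration satisfies one of two conditions. Either its clock is~1 and its right end has height~0 in the other configuration, or its clock is $K-1$ and its left end has height~0 in the other configuration.
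\end{enumerate}
This relation is symmetric and invariant under renaming. Two distinct vertices of $G$ are adjacent if they have consecutive representatives. By invariance, every path of $G$ lifts to a sequence of consecutive configurations.

\paragraph*{Vertex and edge count}

Consider two consecutive configurations and keep, for every name, the longer of its two stacks. By (E1), these stacks hold at most $\lfloor(K+1)/U\rfloor=k-1$ vectors in total. By (V4) there are at most $2B$ arrays. Up to renaming, the rest of the data takes a constant number of values. So $G$ has $O(N^{k-1}\ell^{2B(k-1)})$ edges. The same bound holds for the vertices, since a configuration is consecutive to itself.

To build $G$, we enumerate these pairs over a sufficiently large constant set of names. We replace each configuration by its lexicographically least renaming within that set, and sort.

\subsection{Without an orthogonal tuple, the diameter is at most $K$}

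Assume that $S$ has no orthogonal $k$-tuple. Then any at most $k$ vectors of $S$ have value~1 at a common index.

For a configuration $C$ and an integer $0\leqslant\tau\leqslant K$, we define $C[\tau]$ as follows. Lower every height by $\tau$, stopping at~0, and cut every stack to its prefix of the right length. Delete the guards of life at most~$\tau$. Move each remaining clock by $\tau$ towards the nearer of 0 and $K$, say towards 0 in case of a tie. Each remaining life thus drops by~$\tau$. We have $C[0]=C$, while $C[K]$ has no guard and no positive height.

Take two vertices of $G$. Choose representatives $C$ and $C'$ that use no common name, where a stack name is used if it has positive height or is the end of a guard.

For every $p$ of positive height in $C$ and every $q$ of positive height in $C'$, create a \emph{new guard} with a fresh name, left end $p$ and right end~$q$. Define its array $c$ by letting $c_i$ be an index at which the first $i$ vectors of the stack of $p$ and the first $k-i$ vectors of the stack of $q$ all have value~1. (If a stack is shorter, we take all its vectors.) The stack of $p$ then left-fits $c$, and the stack of $q$ right-fits~$c$. There are at most $K^2$ new guards.

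Set $C_0=C$ and $C_K=C'$. For $0<\tau<K$, let $C_\tau$ be the union of $C[\tau]$, of $C'[K-\tau]$, and of all the new guards with clock~$\tau$. We show that $C_0,\dots,C_K$ is a sequence of consecutive configurations, which gives $\diam(G)\leqslant K$.

\paragraph*{Each $C_\tau$ is a configuration}

Let $0<\tau<K$. The heights sum to at most $K-\tau$ in $C[\tau]$, and to at most $\tau$ in $C'[K-\tau]$. This gives (V1), and the inequalities of (V2) for the new guards. For a guard inherited from $C$, the clock has moved by $\tau$, and the height of each end has dropped by $\tau$ or reached~0. So its inequalities still hold, and the same goes for $C'$. The fitting conditions hold because stacks were only replaced by prefixes.

For (V3), a name from $C$ and a name from $C'$ are the ends of a new guard. Two names of positive height in $C[\tau]$ have height more than $\tau$ in $C$. By (V2), their guard in $C$ has life more than $\tau$, so it is still present. The case of $C'$ is symmetric.

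For (V4), every inherited guard has lost at least one unit of life. The sum is therefore at most $B/3+B/3+K^2\,3^{K-1}=B$.

\paragraph*{$C_\tau$ and $C_{\tau+1}$ are consecutive}

The sum in (E1) is at most $(K-\tau)+(\tau+1)$. The rest of (E1), and (E2), are immediate. It remains to check (E3).

A new guard appears in $C_1$ with clock~1, and its right end has height~0 in $C_0$. It is last present in $C_{K-1}$ with clock $K-1$, and its left end has height~0 in $C_K$.

Now take a guard of $C$ whose clock $\theta$ moves towards~0. It is last present in $C_{\theta-1}$, with clock~1. Its right end has height at most $\theta$ in $C$, hence height~0 in $C_\theta$. Clocks moving towards $K$, and guards of $C'$, are symmetric.

\subsection{With an orthogonal tuple, the diameter is at least $2K-U-2$}

Let $w_1,\dots,w_k$ be an orthogonal $k$-tuple. Let $u$ be the vertex with no guard and a single name of positive height, which is red, has height $K$, and has stack $(w_1,\dots,w_{k-1})$. Define $v$ likewise, with a blue name and the stack $(w_k,\dots,w_2)$.

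Lift a $uv$-path of length $T$ to consecutive configurations $C_0,\dots,C_T$, with height functions $h_0,\dots,h_T$. Let $p$ be the name of height $K$ in $C_0$, and $q$ the one in $C_T$. Their colors differ, so $p\neq q$. By (E1), for every $\tau$,
\begin{equation}\label{eq:heights}
h_\tau(p)\geqslant K-\tau\qquad\text{and}\qquad h_\tau(q)\geqslant K-(T-\tau).
\end{equation}
We may assume that $T\leqslant2K-2$. Set $t=\min(T,K-1)$. By~\eqref{eq:heights}, $p$ has positive height at all times $\tau\leqslant t$, and $q$ has positive height at all times $\tau\geqslant t$. By (V3), some guard $g$ of $C_t$ has ends $p$ and~$q$. We may assume that $p$ is its left end, since otherwise we reverse both the path and the tuple; colors play no further role.

Let $[t_0,t_1]$ be the maximal interval containing $t$ during which $g$ is present. We have $1\leqslant t_0\leqslant t_1\leqslant T-1$. By (E2), the ends of $g$ and its array $c$ are constant on this interval.

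\paragraph*{The guard is present for a long time}

Since $h_{t_0-1}(p)>0$, condition (E3) forces the clock of $g$ to be~1 at time $t_0$. Since $h_{t_1+1}(q)>0$, it forces the clock to be $K-1$ at time $t_1$. Hence
\begin{equation}\label{eq:long}
t_1-t_0\geqslant K-2.
\end{equation}

\paragraph*{The guard cannot see the whole tuple}

Set $i=\lfloor(K-t_0)/U\rfloor$ and $j=\lfloor(K-T+t_1)/U\rfloor$. Both lie between 0 and $k-1$. By~\eqref{eq:heights}, the stack of $p$ has at least $i$ vectors at all times up to $t_0$. By (E1), it thus still starts with $w_1,\dots,w_i$ at time $t_0$, and this prefix left-fits~$c$. Likewise the stack of $q$ starts with $w_k,\dots,w_{k-j+1}$ at time $t_1$, and this prefix right-fits~$c$.

Suppose that $i+j\geqslant k$. Then $i\in[k-1]$ and $k-i\leqslant j$. At index $c_i$, the vectors $w_1,\dots,w_i$ have value~1 by left-fitting, and $w_k,\dots,w_{i+1}$ have value~1 by right-fitting. This contradicts orthogonality. So $i+j\leqslant k-1$, and
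\[
(K-t_0)+(K-T+t_1)\leqslant(i+j+2)U-2\leqslant K+U.
\]
With~\eqref{eq:long}, we get $T\geqslant K+(t_1-t_0)-U\geqslant2K-U-2$. This proves Proposition~\ref{prop:clocks}.

\section{Removing the large degrees}\label{sec:degree}

We now prove Theorem~\ref{thm:undir}. Suppose that an algorithm as in the statement exists, and let $\alpha=2-\frac1k-\varepsilon$. Fix an integer $U\geqslant\max(3,3/\varepsilon)$, so that
\[
\frac{2K-U-2}{K+2}=2-\frac1k-\frac6{kU}\geqslant\alpha.
\]
Build the graph $G$ of Proposition~\ref{prop:clocks}. If $G$ is disconnected, there is an orthogonal $k$-tuple. Otherwise let $M$ be its number of vertices and edges, and set $s=\lceil M^{\delta/2}\rceil$ and $\lambda=\lceil\log_2M\rceil$.

Replace every vertex of $G$ by a rooted binary tree of depth at most $\lambda$, with one leaf per incident edge. Replace every edge by a path of length $s$ between its two leaves. The resulting graph $G'$ has maximum degree at most~3 and $n=O(M^{1+\delta/2})$ vertices.

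Two vertices at distance $r$ in $G$ give roots at distance between $rs$ and $r(s+2\lambda)$ in $G'$. Every vertex of $G'$ is within $s/2+\lambda$ of a root. So without an orthogonal $k$-tuple, the output of the algorithm on $G'$ is at most
\[
\diam(G')\leqslant(K+1)(s+2\lambda)=(K+1)s+o(s).
\]
Since $\delta<1$, we have $n^{\delta/4}=O(M^{3\delta/8})=o(s)$. So with an orthogonal $k$-tuple, the output is at least
\[
(2K-U-2)s/\alpha-n^{\delta/4}\geqslant(K+2)s-o(s).
\]
For $M$ larger than a constant, the output therefore decides the $k$-OV instance. As $\frac k{k-1}\leqslant2$,
\[
\Big(1+\frac\delta2\Big)\Big(\frac k{k-1}-\delta\Big)\leqslant\frac k{k-1}-\frac{\delta^2}2 .
\]
The total time, construction included, is thus $N^{k-(k-1)\delta^2/2}\,\ell^{O(1)}$. This contradicts the $k$-OV hypothesis.\qed

\section{A directed reduction for every ratio below 2}\label{sec:directed}

Take an instance of \ANC{} of size $N$, and let $L=\lceil N^{1/3}\rceil$. After adding disjoint $k$-cycles, we may identify $V_1$ with $X=[L]^3$. Split each $x\in X$ into a vertex $x^{\rm out}$, which keeps the outgoing arcs, and a vertex $x^{\rm in}$, which keeps the incoming arcs. The resulting digraph $H$ has size $\Theta(L^3)$, and its paths have length at most~$k$. Call $x$ \emph{good} if $x^{\rm out}$ reaches $x^{\rm in}$ in $H$, and \emph{bad} otherwise. We must decide whether every $x$ is good.

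Fix an integer $h\geqslant1$. In this section, hidden constants depend on $k$ and~$h$. We build an unweighted digraph $G$ with $\Theta(L^5)$ vertices and arcs. Its diameter is at most $2h+k+2$ if every $x$ is good, and at least $4h$ otherwise.

This proves Theorem~\ref{thm:dir}. Indeed, for $h$ large enough, $4h/(2-\varepsilon)$ exceeds $2h+k+2$ by more than the additive error. The two cases are then distinguished in time $O(L^{5c})=O(N^{5c/3})$.

\subsection{Construction}

A \emph{long label} is an element of $X$, and a \emph{short label} is an element of $[L]$. The two \emph{out-labels} of $x=(x_1,x_2,x_3)$ are $x$ and $x_1$. Its two \emph{in-labels} are $x$ and $x_2$.

\paragraph*{Connectors}

A \emph{connector} is a digraph with a set of \emph{entries} $(\lambda,v)$ and a set of \emph{exits} $(v,\mu)$, where $v$ is a vertex and $\lambda,\mu$ are labels. It \emph{links} $\lambda$ to $\mu$ if there are an entry $(\lambda,v)$, an exit $(v',\mu)$, and a path from $v$ to $v'$, possibly of length~0.

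We define four connectors, named after the kinds of their entry and exit labels. When the entry labels are long, each vertex has a tag $\src\in[L]$. When the exit labels are long, each vertex has a tag $\tgt\in[L]$.

\begin{itemize}
\item \emph{Short--short.} There is one vertex, with an entry and an exit for every short label.

\item \emph{Long--short.} For $a,c\in[L]$, take a copy $H_{a*c}$ of $H$, with $\src=a$. For $x\in X$, add the entry $(x,x^{\rm out})$ and the exit $(x^{\rm in},x_2)$ in the copy $H_{x_1*x_3}$. For $x\in X$ and $b\in[L]\setminus\{x_2\}$, add an isolated vertex with $\src=x_1$, an entry from $x$, and an exit to~$b$.

\item \emph{Short--long.} For $b,c\in[L]$, take a copy $H_{*bc}$, with $\tgt=b$. For $x\in X$, add the entry $(x_1,x^{\rm out})$ and the exit $(x^{\rm in},x)$ in the copy $H_{*x_2x_3}$. For $x\in X$ and $a\in[L]\setminus\{x_1\}$, add an isolated vertex with $\tgt=x_2$, an entry from $a$, and an exit to~$x$.

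\item \emph{Long--long.} For $a,b\in[L]$, take a copy $H_{ab*}$, with $\src=a$ and $\tgt=b$. For $x\in X$, add the entry $(x,x^{\rm out})$ and the exit $(x^{\rm in},x)$ in the copy $H_{x_1x_2*}$. For $a,b,c\in[L]$ and $r\in[3]$, add an isolated vertex with $\src=a$ and $\tgt=b$. It has an entry from every $x$ with $x_1=a$ and $x_r=c$, and an exit to every $y$ with $y_2=b$ and $y_r\neq c$.
\end{itemize}

\begin{observation}\label{obs:tags}
Tags are constant along arcs. An entry $(x,v)$ with a long label has $\src(v)=x_1$, and an exit $(v,y)$ with a long label has $\tgt(v)=y_2$.
\end{observation}

\begin{lemma}\label{lem:link}
In each connector other than short--short, an entry label $\lambda$ fails to be linked to an exit label $\mu$ if and only if $\lambda$ is an out-label and $\mu$ an in-label of the same bad element of~$X$.
\end{lemma}
\begin{proof}
The isolated vertices link exactly the pairs $(\lambda,\mu)$ that are not an out-label and an in-label of a common element. Consider then the labels $\lambda,\mu$ of some $x$. One of them is $x$ itself, and this label is attached to a single copy of $H$. In that copy, the only entry with label $\lambda$ is at $x^{\rm out}$, and the only exit with label $\mu$ is at $x^{\rm in}$. For a short label, this holds because the label supplies the one coordinate that the copy does not fix. So $\lambda$ is linked to $\mu$ exactly when $x$ is good.
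\end{proof}

\paragraph*{Ports and tracks}

A \emph{level} is an integer from 0 to $2h$. It is \emph{long} if it exceeds $h$, and \emph{short} otherwise. For every level $\alpha$ and every label $\lambda$ of the same kind, $G$ has an \emph{out-port} $A(\alpha,\lambda)$ and an \emph{in-port} $B(\alpha,\lambda)$.

For every pair of levels $(\alpha,\beta)$, we add a \emph{track}. Take a fresh copy of the connector whose entry labels have the kind of $\alpha$ and whose exit labels have the kind of~$\beta$. For each entry $(\lambda,v)$, add a directed \emph{entry path} of length $h$ from $A(\alpha,\lambda)$ to~$v$. For each exit $(v,\mu)$, add a directed \emph{exit path} of length $h$ from $v$ to $B(\beta,\mu)$. The inner vertices of these paths are new and inherit the tags of~$v$. Ports do not count as track vertices.

Each track vertex has a \emph{time}. The $i$-th inner vertex of an entry path has time $i$, connector vertices have time $h$, and the $i$-th inner vertex of an exit path has time $h+i$.

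\paragraph*{Back arcs}

Let $w$ be a vertex of time $\theta$ in the track $(\alpha,\beta)$. Set $\alpha'=\alpha-\theta$. We add one arc from $w$ to an out-port, given by the first rule that applies.
\begin{itemize}
\item If $\alpha'\leqslant0$, the port is $A(0,1)$.
\item If $w$ is an inner vertex of an entry path leaving $A(\alpha,\lambda)$, the port is $A(\alpha',\lambda)$. Here a long label $\lambda=x$ is replaced by $x_1$ if $\alpha'$ is short.
\item Otherwise $\theta\geqslant h$, so $\alpha$ is long and $\alpha'$ is short. The port is $A(\alpha',\src(w))$.
\end{itemize}
Symmetrically, set $\beta'=\beta-(2h-\theta)$. We add one arc from an in-port to~$w$.
\begin{itemize}
\item If $\beta'\leqslant0$, the port is $B(0,1)$.
\item If $w$ is an inner vertex of an exit path entering $B(\beta,\mu)$, the port is $B(\beta',\mu)$. Here a long label $\mu=y$ is replaced by $y_2$ if $\beta'$ is short.
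\item Otherwise $\theta\leqslant h$, so $\beta$ is long and $\beta'$ is short. The port is $B(\beta',\tgt(w))$.
\end{itemize}
Finally, we add an arc from every in-port to $A(0,1)$, and from $B(0,1)$ to every out-port.

\paragraph*{Vertex and arc count}

A connector has at most $L^2$ copies of $H$, $O(L^4)$ isolated vertices, and $O(L^5)$ entries and exits. There are $(2h+1)^2$ tracks, $O(L^3)$ ports, and at most two back arcs per vertex. So $G$ has $\Theta(L^5)$ vertices and arcs, and is built in time $O(L^5)$.

\subsection{Without a bad element, the diameter is at most $2h+k+2$}

By Lemma~\ref{lem:link}, every connector links all its pairs of labels. So every out-port reaches every in-port by a path of length at most $2h+k$. Every vertex is an out-port or has an arc to one. Every vertex is an in-port or has an arc from one. The bound follows.

\subsection{With a bad element, the diameter is at least $4h$}

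Let $x$ be bad, and let $\mathcal P$ be a path from $A(2h,x)$ to $B(2h,x)$. A \emph{crossing} is a subpath of $\mathcal P$ from an out-port to an in-port, with no port in between. An out-port can only be left by an entry path, and an in-port can only be entered by an exit path. So a crossing has length at least $2h$, and the connector of its track links the labels of its two ends.

The path $\mathcal P$ has at least one crossing, and we are done if it has two. Assume that it has exactly one. Then all its out-ports come before all its in-ports.

\begin{lemma}\label{lem:ports}
If $A(\alpha,\lambda)$ is on $\mathcal P$, then at least $2h-\alpha$ arcs precede it, and either $\alpha=0$ or $\lambda$ is an out-label of~$x$. If $B(\beta,\mu)$ is on $\mathcal P$, then at least $2h-\beta$ arcs follow it, and either $\beta=0$ or $\mu$ is an in-label of~$x$.
\end{lemma}
\begin{proof}
The first statement holds for $A(2h,x)$. Suppose that it holds for $A(\alpha,\lambda)$, and that the next port is an out-port. The path enters a track by an entry path, reaches some vertex $w$ of time $\theta$ after at least $\theta$ arcs, and takes the back arc leaving~$w$. The next port has level $\max(\alpha-\theta,0)$, which gives the count of arcs.

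If this level is positive, then so is $\alpha$, and $\lambda$ is an out-label of~$x$. If $w$ is an inner vertex of the entry path, the new label is $x$ or $x_1$ by construction. Otherwise $\lambda=x$, and the new label is $\src(w)=x_1$ by Observation~\ref{obs:tags}.

The second statement follows by the same induction, run backwards from $B(2h,x)$ with exit paths and the tag $\tgt$.
\end{proof}

Let the crossing go from $A(\alpha,\lambda)$ to $B(\beta,\mu)$. We claim that $\alpha+\beta\leqslant2h$. This is clear if $\alpha$ or $\beta$ is~0. Otherwise, by Lemma~\ref{lem:ports}, the connector links an out-label of $x$ to an in-label of~$x$. By Lemma~\ref{lem:link} it is the short--short connector, so $\alpha,\beta\leqslant h$.

The length of $\mathcal P$ is thus at least $(2h-\alpha)+2h+(2h-\beta)\geqslant4h$. This completes the proof of Theorem~\ref{thm:dir}.\qed

\section{Two approximation algorithms}\label{sec:algo}

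We view undirected graphs as symmetric digraphs, and assume that $G$ is strongly connected with $n\geqslant2$.

To get ratio $2-\varepsilon$, it suffices to design a \emph{tester}. Given an integer $D\geqslant0$, it accepts only if $\diam(G)>D$, and it accepts with high probability if $\diam(G)>(2-\varepsilon)D$. Binary search then finds, in $O(\log n)$ calls, a rejected value $D$ such that $D=0$ or $D-1$ is accepted. With high probability this value satisfies $D\leqslant\diam(G)\leqslant(2-\varepsilon)D$. The time bounds below hold with high probability, and a tester that exceeds its bound stops and rejects.

To \emph{scan} a vertex is to run Dijkstra's algorithm from and to it, and to accept if a distance above $D$ is found. In the analysis of acceptance, $a$ and $b$ are fixed vertices with $d(a,b)>(2-\varepsilon)D$. The triangle inequality gives the following.

\begin{observation}\label{obs:scan}
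If $d(a,v)\leqslant(1-\varepsilon)D$ or $d(v,b)\leqslant(1-\varepsilon)D$, then scanning $v$ accepts.
\end{observation}

\subsection{Three subroutines}

The first subroutine is a standard dichotomy~\cite{RV13,Chechik14,Li21}.

\begin{lemma}\label{lem:dich}
Given $1\leqslant\sigma\leqslant m$ and $0\leqslant r\leqslant D$, in time $\Ot(m)$ and with high probability, we either accept through a scan or find one of the following:
\begin{enumerate}
\item[\rm(Y)] a set $Y$ of size $\Ot(m/\sigma)$ with $d(Y,v)\leqslant r$ for every vertex $v$;
\item[\rm(X)] a set $X$ of size $O(\sigma)$ with $d(v,X)\leqslant D-r$ for every vertex $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ consist of the heads of $\Theta((m/\sigma)\log m)$ random arcs, and run Dijkstra's algorithm from the set $Y$. If (Y) fails, take $w$ with $d(Y,w)>r$ and scan it. The set $Y$ misses the ball $W=\{v:d(v,w)\leqslant r\}$. By a union bound over $w$, with high probability fewer than $\sigma$ arcs have their head in~$W$. Let $X$ be the set of endpoints of these arcs; it contains~$W$.

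For $v\notin W$, let $x$ be the last vertex outside $W$ on a shortest path from $v$ to~$w$. Then $x\in X$. If the scan did not accept, $d(v,x)=d(v,w)-d(x,w)<D-r$.
\end{proof}

For a set $X$ and a radius $\rho$, the \emph{load} of a vertex $v$ is the number of $x\in X$ with $d(x,v)\leqslant\rho$. The second subroutine, which we call \emph{thinning}, makes all the loads small. It estimates them by sampling, in the spirit of Cohen~\cite{Cohen97}.

\begin{lemma}\label{lem:thin}
Given $X$, $\rho\geqslant0$ and $1\leqslant L\leqslant m$, in time $\Ot(mL)$ and with high probability, we find a set $Z$ of at most $2L$ vertices such that all loads with respect to $X'=\{x\in X:d(x,Z)>\rho\}$ are at most $|X|/L$.
\end{lemma}
\begin{proof}
If $|X|\leqslant L$, take $Z=X$. Otherwise let $P=|X|/L$, and start with $Z=\emptyset$ and $X'=X$.

In one round, draw $\Theta(\log m)$ independent subsets of $X'$, keeping each element with probability $1/P$. Run Dijkstra's algorithm from each subset. A vertex of load above $P$ is within distance $\rho$ of a given subset with probability at least $1-1/e>0.63$. For a vertex of load at most $P/2$, this probability is at most $1/2$. Call a vertex \emph{heavy} if this happens for at least $56\%$ of the subsets. By Chernoff bounds, with high probability every vertex of load above $P$ is heavy, and every heavy vertex has load above $P/2$.

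If no vertex is heavy, stop. Otherwise add one heavy vertex to $Z$, update $X'$ by a backward search, and start a new round. Each addition removes more than $P/2$ elements from $X'$, so there are at most $2L$ additions.
\end{proof}

The third subroutine compares two thinned sets. Add a loop of weight~0 at every vertex. Given radii $\rho,\rho'\geqslant0$, call a pair $(x,y)$ \emph{joined} if some arc $vv'$ satisfies
\[
d(x,v)\leqslant\rho,\qquad d(v',y)\leqslant\rho',\qquad d(x,v)+\operatorname{weight}(vv')+d(v',y)\leqslant D.
\]
A joined pair has $d(x,y)\leqslant D$.

\begin{lemma}\label{lem:join}
Suppose that the loads are at most $P$ for $X$ with radius $\rho$, and at most $Q$ for $Y$ with radius $\rho'$ in the reversed graph. Then all the joined pairs of $X\times Y$ can be found in time $\Ot(m(P+1)(Q+1)+|X||Y|)$.

Moreover, if $d(x,y)\leqslant D$ and $(x,y)$ is not joined, then every shortest path from $x$ to $y$ has a vertex $v'$ with $d(x,v')>\rho$ and $d(v',y)>\rho'$.
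\end{lemma}
\begin{proof}
Run Dijkstra's algorithm from each $x\in X$ up to radius $\rho$, and backwards from each $y\in Y$ up to radius $\rho'$. Each arc is examined at most $P+Q$ times in total. Then, for each arc, try the at most $PQ$ pairs that meet the first two conditions.

For the second statement, let $v$ be the last vertex of the path with $d(x,v)\leqslant\rho$. If $v=y$, the loop at $y$ joins the pair. So $v$ has a successor $v'$, and $d(x,v')>\rho$. Since the arc $vv'$ does not join the pair, $d(v',y)>\rho'$.
\end{proof}

\subsection{Directed graphs}

We prove Theorem~\ref{thm:algdir}. Set $\varepsilon=\frac1{2k}$, $u=\varepsilon D$, $\Lambda=m^{1/(3k-1)}$ and $L=\Lambda^k$. Our time budget is $\Ot(mL)$.

\paragraph*{Choosing two sets}

For $i=0,\dots,k-1$, apply Lemma~\ref{lem:dich} with $\sigma=L\Lambda^i$ and $r=(2i+1)u$.

If $i=0$ has outcome (X), we get $O(L)$ vertices, one of which is within $D-u$ from~$a$. If $i=k-1$ has outcome (Y), then $\sigma=m/L$, and we get $\Ot(L)$ vertices, one of which reaches $b$ within $D-u$. In both cases we scan these vertices and stop, which is correct by Observation~\ref{obs:scan}.

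Otherwise there is an $i\in[k-1]$ such that $i-1$ has outcome (Y) and $i$ has outcome (X). The two sets satisfy
\[
|X|=O(L\Lambda^i)\qquad\text{and}\qquad|Y|=\Ot\big(m/(L\Lambda^{i-1})\big)=\Ot(L\Lambda^{k-i}).
\]
They contain vertices $x\in X$ and $y\in Y$ with $d(a,x)\leqslant D-(2i+1)u$ and $d(y,b)\leqslant(2i-1)u$. Hence $d(x,y)>(2D-u)-(D-2u)\geqslant D$.

\paragraph*{Thinning and joining}

Set $\rho=2iu$ and $\rho'=D-\rho$. Thin $X$ with radius $\rho$, and thin $Y$ with radius $\rho'$ in the reversed graph. This gives $X'$ and $Y'$. Scan the $O(L)$ vertices of the two sets~$Z$.

We have $d(a,x)+\rho\leqslant D-u$ and $\rho'+d(y,b)\leqslant D-u$. So if $x$ or $y$ was removed, one of these scans accepts, by Observation~\ref{obs:scan}. We may thus assume that $x\in X'$ and $y\in Y'$.

Since $\rho+\rho'=D$, Lemma~\ref{lem:join} shows that a pair is joined if and only if its distance is at most~$D$. We accept exactly when some pair of $X'\times Y'$ is not joined. Such an acceptance is always correct, and $(x,y)$ is such a pair.

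The loads are $O(\Lambda^i)$ and $\Ot(\Lambda^{k-i})$, and $|X||Y|=\Ot(\Lambda^{3k})=\Ot(m\Lambda)$. So this step takes time $\Ot(m\Lambda^k)=\Ot(mL)$, as do all the others.\qed

\subsection{Undirected graphs}

We prove Theorem~\ref{thm:algundir}. After contracting the edges of weight~0, we use the following form of the Thorup--Zwick distance oracle, where $\Hub(v)$ consists of the bunch and the pivots of~$v$.

\begin{theorem}[\cite{TZ05}]\label{thm:tz}
Fix $\kappa\geqslant1$. In an undirected weighted graph, in time $\Ot(mn^{1/\kappa})$ and with high probability, one can compute for every vertex $v$ a set $\Hub(v)$ of $\Ot(n^{1/\kappa})$ vertices, together with their distances to $v$, such that for all $v,v'$ some $z\in\Hub(v)\cap\Hub(v')$ satisfies $d(v,z)+d(z,v')\leqslant(2\kappa-1)d(v,v')$.
\end{theorem}

Set $\eta=\frac1{64\kappa}$, $\varepsilon=\frac14+\eta$, $L=m^\gamma$ and $\rho=(1-2\varepsilon)D$. Thus $D-2\rho=4\eta D$.

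Apply Lemma~\ref{lem:dich} with $\sigma=L$ and $r=\varepsilon D$. With outcome (X), scanning $X$ suffices. With outcome (Y), we have $|Y|=\Ot(m/L)$, and $Y$ has vertices $x$ and $y$ within $\varepsilon D$ of $a$ and $b$ respectively. Hence
\begin{equation}\label{eq:far}
d(x,y)>(2-3\varepsilon)D=(5/4-3\eta)D.
\end{equation}
Thin $Y$ with radius $\rho$ to get $Y'$, and scan~$Z$. As $\varepsilon D+\rho=(1-\varepsilon)D$, we may again assume that $x,y\in Y'$. Find the joined pairs of $Y'\times Y'$, with $\rho'=\rho$. This takes time $\Ot(m+m^3/L^4+m^2/L^2)$, which is $\Ot(mL)$ since $\gamma>2/5$.

\paragraph*{Bridging the gap}

For $p\in Y'$, let $R(p)$ be the set of vertices $v$ having a neighbor $v_0$ with $d(p,v_0)\leqslant\rho$ and $d(p,v_0)+\operatorname{weight}(v_0v)\leqslant D-\rho$. Let
\[
F(p)=\bigcup_{v\in R(p)}\{z\in\Hub(v):d(v,z)\leqslant(2\kappa-1)\,4\eta D\}.
\]
We accept exactly when some pair $(p,q)$ of $Y'\times Y'$ is not joined and has $F(p)\cap F(q)=\emptyset$.

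Such an acceptance is correct. Indeed, suppose that $d(p,q)\leqslant D$ and that $(p,q)$ is not joined. On a shortest $pq$-path, let $v$ be the first vertex with $d(p,v)>\rho$, and $v'$ the last vertex with $d(v',q)>\rho$. By Lemma~\ref{lem:join}, they exist and $v$ does not come after~$v'$. So $v\in R(p)$, $v'\in R(q)$ and $d(v,v')<D-2\rho=4\eta D$. Theorem~\ref{thm:tz} then gives a vertex of $F(p)\cap F(q)$.

On the other hand, if $F(p)$ meets $F(q)$, then
\[
d(p,q)\leqslant2(D-\rho)+2(2\kappa-1)\,4\eta D=(5/4-4\eta)D.
\]
By~\eqref{eq:far}, the pair $(x,y)$ is not joined and has $F(x)\cap F(y)=\emptyset$. So we accept.

\paragraph*{Running time}

Set $J=m/L$. There are $\Ot(J)$ sets $F(p)$. The loads are $\Ot(m/L^2)$, so the sets $R(p)$ have total size $\Ot(J^2)$. The sets $F(p)$ therefore have total size $\Ot(J^2m^{1/\kappa})$, and are computed within that time.

To find the intersecting pairs, let $\Delta=J^{(\omega-1)/2}$. For each vertex lying in at most $\Delta$ of the sets, enumerate the pairs of sets containing it. The remaining $\Ot(J^2m^{1/\kappa}/\Delta)$ vertices are handled by $\Ot(Jm^{1/\kappa}/\Delta)$ products of square matrices of order $\Ot(J)$. Both parts take time $J^{(\omega+3)/2}m^{1/\kappa+o(1)}$, which is $m^{1+\gamma+o(1)}$ by the choice of~$\gamma$.

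Theorem~\ref{thm:tz} fits in this budget for $\kappa\geqslant2$, as then $\gamma\geqslant1/\kappa$. For $\kappa=1$ we have $\gamma>1/2$, and the statement follows from the $3/2$-approximation of~\cite{Chechik14}.\qed

\begin{thebibliography}{99}

\bibitem{ADLV23}
A.~Abboud, M.~Dalirrooyfard, R.~Li, and V.~Vassilevska Williams.
On diameter approximation in directed graphs.
In \emph{ESA}, 2023. arXiv:2307.07583.

\bibitem{ADVXXZ25}
J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, and R.~Zhou.
More asymmetry yields faster matrix multiplication.
In \emph{SODA}, 2025.

\bibitem{Backurs18}
A.~Backurs, L.~Roditty, G.~Segal, V.~Vassilevska Williams, and N.~Wein.
Towards tight approximation bounds for graph diameter and eccentricities.
In \emph{STOC}, 2018. arXiv:1808.08494.

\bibitem{Bonnet20}
\'E.~Bonnet.
Inapproximability of Diameter in super-linear time: Beyond the 5/3 ratio.
In \emph{STACS}, 2021. arXiv:2008.11315.

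\bibitem{Bonnet21}
\'E.~Bonnet.
4 vs 7 sparse undirected unweighted Diameter is SETH-hard at time $n^{4/3}$.
In \emph{ICALP}, 2021. arXiv:2101.02312.

\bibitem{CGR16}
M.~Cairo, R.~Grossi, and R.~Rizzi.
New bounds for approximating extremal distances in undirected graphs.
In \emph{SODA}, 2016.

\bibitem{Chechik14}
S.~Chechik, D.~H. Larkin, L.~Roditty, G.~Schoenebeck, R.~E. Tarjan, and V.~Vassilevska Williams.
Better approximation algorithms for the graph diameter.
In \emph{SODA}, 2014.

\bibitem{Chukhin26}
N.~Chukhin.
Exhaustive search is hard to beat in constant depth for Hyperclique and Orthogonal Vectors.
arXiv:2611.06231, 2026.

\bibitem{Cohen97}
E.~Cohen.
Size-estimation framework with applications to transitive closure and reachability.
\emph{J. Comput. Syst. Sci.}, 55(3):441--453, 1997.

\bibitem{DLV21}
M.~Dalirrooyfard, R.~Li, and V.~Vassilevska Williams.
Hardness of approximate diameter: Now for undirected graphs.
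In \emph{FOCS}, 2021. arXiv:2106.06026.

\bibitem{DW21}
M.~Dalirrooyfard and N.~Wein.
Tight conditional lower bounds for approximating diameter in directed graphs.
In \emph{STOC}, 2021. arXiv:2011.03892.

\bibitem{KRQV26}
Y.~Kirkpatrick, L.~Roditty, R.~Qi, and V.~Vassilevska Williams.
New diameter approximations via distance oracle techniques.
In \emph{ICALP}, 2026. arXiv:2604.27142.

\bibitem{Li21}
R.~Li.
Settling SETH vs.\ approximate sparse directed unweighted diameter (up to (NU)NSETH).
In \emph{STOC}, 2021. arXiv:2008.05106.

\bibitem{ETH26}
OpenAI.
The exponential time hypothesis is false.
Preprint, October 2026. \url{https://github.com/openai/math}.

\bibitem{RV13}
L.~Roditty and V.~Vassilevska Williams.
Fast approximation algorithms for the diameter and radius of sparse graphs.
In \emph{STOC}, 2013.

\bibitem{TZ01}
M.~Thorup and U.~Zwick.
Compact routing schemes.
In \emph{SPAA}, 2001.

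\bibitem{TZ05}
M.~Thorup and U.~Zwick.
Approximate distance oracles.
\emph{J. ACM}, 52(1):1--24, 2005.

\bibitem{Williams05}
R.~Williams.
A new algorithm for optimal 2-constraint satisfaction and its implications.
\emph{Theor. Comput. Sci.}, 348(2--3):357--365, 2005.

\end{thebibliography}

\end{document}
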